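\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\cali}{\mathcal{I}}
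\newcommand{\cals}{\mathcal{S}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\wt}{\widetilde}
\newcommand{\arc}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Geometric models for all t-structures of a gentle algebra]{Geometric models for all t-structures on the derived category of a gentle algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all t-structures on the bounded derived category of an arbitrary gentle algebra. They correspond bijectively to graded geodesic laminations of the marked surface, together with a subset of $k^*$ for each closed leaf of finite grading. The indecomposable objects of the heart are given by the zigzag curves of the lamination and by these closed leaves. Chang's model for the algebraic hearts is the case of finitely many arcs with finite gradings.

As an application, we construct a bounded heart which is not a Happel--Reiten--Smal\o{} tilt of any algebraic heart.
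\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The derived category of a gentle algebra $A$ can be read from a marked surface. Indecomposable objects are graded curves, morphisms are intersections, and mapping cones are obtained by resolving intersections \cite{HKK17,LP20,OPS18}. The module category has a similar model \cite{BC21}.

Chang \cite{C23} placed both models on one surface and used this to describe the \emph{algebraic} hearts in $\cald^b(A)$, that is, the bounded hearts of finite length. Such a heart is given by a \emph{graded simple coordinate}: a finite set of graded arcs which cuts the surface into polygons, each containing one $\circ$-marked point. The heart is the module category of a gentle algebra, and its indecomposable objects are the zigzag curves of the coordinate.

In general there are many other t-structures, and several families of them are understood. Chan and Demonet \cite{CD20} classify the torsion classes of a gentle algebra. Combined with \cite{C23}, this describes the Happel--Reiten--Smal\o{} (HRS) tilts of algebraic hearts. For surfaces without punctures, the hearts of stability conditions come from flat structures, by Haiden, Katzarkov and Kontsevich \cite{HKK17} and Takeda \cite{T18}. The t-structures which are stable under shift are classified by Kop\v{r}iva and \v{S}\v{t}ov\'i\v{c}ek \cite{KS22}. Complete descriptions of the bounded t-structures are known in special cases, such as the Kronecker algebra \cite{GKR04} and derived-discrete algebras of finite global dimension \cite{BPP17}. To our knowledge there has been no classification for a general gentle algebra, even of the bounded t-structures.

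In this paper we classify all t-structures. No hypothesis is made on the algebra, and the t-structures need not be bounded or non-degenerate. We replace the finite set of arcs by a geodesic lamination, whose leaves may be closed, may spiral, or may form an irrational minimal set. A \emph{graded lamination} carries a continuous grading which is allowed to take the values $\pm\infty$. Each complementary region is a polygon around one $\circ$-point whose corners have non-positive degree, or is bounded by leaves of one infinite grading (Definition \ref{def:lamination}). A \emph{parametrised lamination} has in addition a subset of $k^*$ attached to each closed leaf of finite grading.

\begin{theoremA}[Theorem \ref{thm:main}]\label{thmA}
Let $A$ be a gentle algebra. There is a bijection between the parametrised laminations of its marked surface and the t-structures on $\cald^b(A)$. A curve which crosses the lamination lies in $\cald^{\leq 0}$ (respectively $\cald^{\geq 0}$) if and only if all its crossings have degree $\leq 0$ (respectively $\geq 0$).
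\end{theoremA}

Chang's description of the indecomposable objects then extends to every heart.

\begin{theoremA}[Theorem \ref{thm:heart}]\label{thmB}
Up to shift, the indecomposable objects in the heart of any t-structure on $\cald^b(A)$ are the objects supported on the zigzag curves of its lamination and on the closed leaves of finite grading. The t-structure is bounded if and only if all gradings are finite. It is algebraic if and only if, moreover, the lamination is a simple coordinate.
\end{theoremA}

One might expect every bounded heart to be a tilt of an algebraic one, so that the bounded case would follow from \cite{C23} and \cite{CD20}. This is false.

\begin{theoremA}[Theorem \ref{thm:example}]\label{thmC}
There is a gentle algebra with four vertices whose derived category has a bounded heart which is neither an HRS-tilt of an algebraic heart nor the heart of a stability condition.
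\end{theoremA}

The main step is to recover a lamination from an abstract t-structure. We show that the truncation of an arc is a finite chain of arcs. This divides the directions at each $\circ$-point into sectors, and the sectors are bounded by the sides of the polygons. Several ideas have precedents. Chains of arcs describe Harder--Narasimhan filtrations in \cite{HKK17,T18}. Infinite non-crossing curves, with sets of parameters on the closed ones, appear for torsion classes in \cite{CD20}; see also \cite{BL19} for the annulus. Our coordinates for graded curves are like those of \cite{IT15}. The proof does not use the classifications in these papers or in \cite{C23}.

Section \ref{sec:prelim} recalls the surface model. In Section \ref{sec:model} we define graded laminations and construct their t-structures, and in Section \ref{sec:converse} we prove that each t-structure arises from exactly one of them. Section \ref{sec:heart} treats the hearts, and Section \ref{sec:example} contains the example.

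\section{Preliminaries}\label{sec:prelim}

Throughout, $k$ is an algebraically closed field, $A$ is a connected finite-dimensional gentle $k$-algebra, and $\cald=\cald^b(A)$ is the bounded derived category of finite-dimensional right $A$-modules. It is Hom-finite and Krull--Schmidt. We give $\Zb=\Z\cup\{\pm\infty\}$ the order topology, and put $\pm\infty+n=\pm\infty$ for $n\in\Z$.

\subsection{t-structures and hearts}

Subcategories are full and closed under isomorphisms and finite direct sums. We write $\mathcal X*\mathcal Y$ for the class of objects $E$ which occur in a triangle $X\to E\to Y\to X[1]$ with $X\in\mathcal X$ and $Y\in\mathcal Y$. If $\mathcal X$ and $\mathcal Y$ are closed under summands and $\Hom(\mathcal X,\mathcal Y)=0$, then $\mathcal X*\mathcal Y$ is closed under summands \cite[Proposition 2.1]{IY08}.

A \emph{t-structure} \cite{BBD82} is a pair $(\calu,\calv)$ of subcategories closed under summands such that
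\[\calu[1]\subseteq\calu,\qquad \Hom(\calu,\calv)=0,\qquad \cald=\calu*\calv .\]
Put $\cald^{\leq n}=\calu[-n]$ and $\cald^{>n}=\cald^{\geq n+1}=\calv[-n]$. The truncation triangle of $X$ is written $\tau_{\leq0}X\to X\to\tau_{\geq1}X\to$. The \emph{heart} is $\calh=\cald^{\leq0}\cap\cald^{\geq0}$. The t-structure is \emph{bounded} if each object lies in $\cald^{\geq -n}\cap\cald^{\leq n}$ for some $n$. It is \emph{algebraic} if it is bounded and $\calh$ is a length category with finitely many simple objects. Two t-structures with $\calu\subseteq\calu'$ and $\calv\subseteq\calv'$ are equal, and so are two bounded t-structures with $\calh\subseteq\calh'$.

Objects $S_1,\dots,S_n$ form a \emph{simple-minded collection} if they generate $\cald$, $\Hom(S_i,S_j[m])=0$ for $m<0$, and $\dim\Hom(S_i,S_j)=\delta_{ij}$. Their extension closure is then an algebraic heart \cite{KY14}.

\subsection{Marked surfaces and their universal covers}

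Let $\cals$ be the marked surface of $A$ \cite{OPS18}, with the conventions of \cite{C23}. Marked points $\circ$ and $\bullet$ alternate on each boundary component. There is also an interior $\circ$-point, called a \emph{puncture}, for each oriented cycle with full relations. Away from the punctures $\cals$ carries a line field $\eta$, with respect to which curves are graded \cite{LP20}.

Remove the marked points, and choose a complete hyperbolic metric of finite area with geodesic boundary. Punctures become cusps and boundary marked points become spikes. The universal cover $\wt\cals$ is a convex subset of the hyperbolic plane, with deck group $G$. Let $\cali$ be its set of ideal points, and let $\Pi\subseteq\cali$ be the set of lifts of $\circ$-points. We identify the circle at infinity with $\R/\Z$, and also regard $\cali$ and $\Pi$ as $1$-periodic subsets of $\R$.

The set $\cali$ is closed and nowhere dense. Each complementary interval is spanned by a lift of a boundary segment, so one of its endpoints lies in $\Pi$ and the other is a $\bullet$-point. Lifts of boundary marked points are isolated in $\cali$. It follows that
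\begin{equation}\label{eq:dense}
\text{between any two distinct points of $\cali\setminus\Pi$ there is a point of $\Pi$.}
\end{equation}

Since $\wt\cals$ is contractible, the lift of $\eta$ is homotopic to a constant line field in the Klein model. A grading of a chord is then a real lift of its direction modulo $\pi$. The chord with endpoints $x,y\in\R/\Z$ has direction $\pi(x+y+\frac12)$. So the \emph{graded geodesics} are the pairs
\[\arc xy\quad\text{with } x,y\in\cali,\ x<y<x+1,\qquad\text{and}\qquad \arc xy[1]=\arc y{x+1}.\]
We write
\[\arc xy\preceq\arc{x'}{y'}\quad\text{if}\quad x\leq x'<y\leq y'<x+1 .\]
For the appropriate orientation of the circle, this says that the two graded geodesics are equal or that there is an oriented intersection of degree zero from the first to the second. The group $G$ acts continuously on graded geodesics, commutes with $[1]$ and preserves $\preceq$. An \emph{arc} is a graded geodesic $\arc xy$ with $x,y\in\Pi$. We use the convention $\arc tt=\arc t{t+1}=0$.

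\subsection{The geometric model of the derived category}

We now state what we use about $\cald$. Parts (1), (2), (3) and (5) below are the description of objects, morphisms and cones in \cite[Section 2, Theorems 3.3 and 4.1]{OPS18}, read in the universal cover. They rest on \cite{BM03,ALP16,CPS19}. For (4) see \cite{B11,ALP16} and \cite{H91}.

\begin{proposition}\label{prop:model}
\begin{enumerate}[\rm(1)]
\item The indecomposable objects of $\cald$ are the \emph{string objects} and the \emph{band objects}. String objects correspond to $G$-orbits of arcs. For each graded primitive closed geodesic and each $\lambda\in k^*$ there is a family of band objects $B_m$, $m\geq1$. We call the string objects and the band objects $B_1$ \emph{elementary}.
\item For elementary $X$ and $Y$, the space $\Hom(X,Y)$ has a basis indexed by the $G$-orbits of pairs of lifts $\wt X\preceq\wt Y$. Here the pairs with $\wt X=\wt Y$ are counted only if $X\cong Y$, and there is one more basis element if $X$ is a band object and $Y\cong X[1]$.
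\item If $\arc uv\preceq\arc xy$ are arcs, the basis morphism fits into a triangle
\[\arc uv\longrightarrow\arc xy\longrightarrow\arc x{u+1}\oplus\arc vy\longrightarrow\arc uv[1].\]
The cone of a basis morphism from a string object to an elementary band object is a string object.
\item Band objects are perfect, and there are Auslander--Reiten triangles
\[B_m\longrightarrow B_{m-1}\oplus B_{m+1}\longrightarrow B_m\longrightarrow B_m[1]\qquad(B_0=0).\]
In particular $\Hom(Y,B_m[1])$ is dual to $\Hom(B_m,Y)$ for every $Y\in\cald$.
\item Let $q\in\Pi$ be a puncture. Let $g$ be the generator of its stabiliser whose lift to $\R$ fixing $q+\Z$ moves all other points upwards. There is an integer $w\geq1$ such that $\arc q{gy}\cong\arc qy[w]$ in $\cald$ for all arcs $\arc qy$.
\end{enumerate}
\end{proposition}

As in (3) and (5), we denote an arc and its string object by the same symbol. By (4),
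\begin{equation}\label{eq:tube}
\text{a subcategory closed under extensions and summands contains all $B_m$ or none.}
\end{equation}

\section{A geometric model for the t-structures of a gentle algebra}\label{sec:model}

\subsection{Graded laminations}

For a geodesic $\ell$, let $E(\ell)\subseteq\R$ be the set of real numbers lying over its endpoints. For $z\in E(\ell)$ with neighbours $z^-<z<z^+$ in $E(\ell)$, put
\[\Bx(\ell,z)=\{\arc xy\mid z^-<x<z<y<z^+\}.\]
A graded geodesic which crosses $\ell$ lies in exactly one box, and $\Bx(\ell,z)[1]=\Bx(\ell,z^+)$.

\begin{definition}
An \emph{extended grading} of $\ell$ is a function $\mu_\ell\colon E(\ell)\to\Zb$ with $\mu_\ell(z^+)=\mu_\ell(z)-1$. The \emph{degree} of $X\in\Bx(\ell,z)$ at $\ell$ is $\deg_\ell X=\mu_\ell(z)$.
\end{definition}

An extended grading is \emph{finite}, or \emph{infinite} with constant value $+\infty$ or $-\infty$. A finite one amounts to an ordinary grading, namely $\arc{z^-}z$ where $\mu_\ell(z)=0$. The action of $G$ extends to extended gradings and preserves degrees.

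A \emph{lamination} $\Lambda$ is a closed $G$-invariant set of pairwise disjoint geodesics, its \emph{leaves}, with endpoints in $\cali\setminus\Pi$. A leaf is \emph{closed} if it covers a closed geodesic. The components of $\wt\cals\setminus\Lambda$ are the \emph{regions}, and the leaves bounding a region are its \emph{sides}. We use three standard facts \cite{CEG87}. The union of the leaves is nowhere dense. Simple geodesics of $\cals$ which do not end at a cusp avoid a fixed neighbourhood of it. A lift of a closed geodesic which shares an endpoint with a leaf is itself a leaf.

A region is a \emph{polygon around $p\in\Pi$} if its ideal points are $p$ and an increasing sequence of \emph{vertices} $z_i\in(p,p+1)\setminus\Pi$ of one of two kinds.
\begin{enumerate}[\rm(a)]
\item The point $p$ is on the boundary, the sequence is finite, and its first and last terms are the $\bullet$-points adjacent to $p$.
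\item The point $p$ is a puncture, and the sequence is indexed by $\Z$ and is invariant under the stabiliser of $p$.
\end{enumerate}
Its sides are the leaves $\ell_i$ joining $z_{i-1}$ to $z_i$. We say that the points of $(z_{i-1},z_i)+\Z$ lie \emph{behind} $\ell_i$. If the leaves have extended gradings, put $d_i=\mu_{\ell_i}(z_{i-1})$. The polygon is \emph{admissible} if
\[d_i>d_{i+1}\quad\text{for all consecutive sides } \ell_i,\ell_{i+1}.\]
When both sides are finite, the \emph{degree of the corner} at $z_i$ is $\mu_{\ell_{i+1}}(z_i)-\mu_{\ell_i}(z_i)=d_{i+1}-d_i+1$, and admissibility says that it is $\leq0$.

\begin{definition}\label{def:lamination}
A \emph{graded lamination} is a lamination $\Lambda$ with a $G$-invariant family $\mu=(\mu_\ell)$ of extended gradings such that:
\begin{enumerate}[\rm(1)]
\item $\mu_\ell(z)\in\Zb$ depends continuously on the pair $(\ell,z)$;
\item each region is an admissible polygon or an \emph{infinite region}, meaning that it does not meet $\partial\wt\cals$ and that all its sides have the same infinite grading, called its \emph{sign};
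\item the sides of the admissible polygons are dense in $\Lambda$.
\end{enumerate}
A \emph{parametrised lamination} $L=(\Lambda,\mu,\Omega)$ is a graded lamination together with a subset $\Omega_c\subseteq k^*$ of band parameters for each closed geodesic $c$ covered by a finite leaf.
\end{definition}

From now on, a polygon of a graded lamination means an admissible one, and $\bbp_p$ denotes the polygon around $p$.

\begin{remark}\label{rem:spiral}
If $\Lambda$ consists of finitely many $\bullet$-arcs modulo $G$, all with finite grading, then it is a simple coordinate in the sense of \cite{C23}. The corner degrees are the numbers $F^*$ of that paper.

On the other hand, suppose that two finite sides meet at an endpoint $z$ of a finite closed leaf $\ell$. Powers of a generator of the stabiliser of $\ell$ fix its grading and move both sides towards $\ell$. By continuity both gradings have the value $\mu_\ell(z)$ at $z$. So such a corner always has degree $0$.
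\end{remark}

\begin{definition}\label{def:deg}
Let $L$ be a parametrised lamination, and let $X$ be an indecomposable object with lift $\wt X=\arc xy$. We define $\Deg X\subseteq\Zb$ as follows.
\begin{enumerate}[\rm(1)]
\item If $\wt X$ crosses a leaf, $\Deg X$ is the set of all $\deg_\ell\wt X$, for $\ell$ a leaf crossed by $\wt X$.
\item If $\wt X$ lies in an infinite region or is an infinite leaf, $\Deg X$ consists of the corresponding sign.
\item If $\wt X$ is a finite leaf $\ell$ over $c$ and $X$ has parameter $\lambda$, then $\Deg X=\{\mu_\ell(y)\}$ for $\lambda\in\Omega_c$, and $\Deg X=\{\mu_\ell(y)+1\}$ for $\lambda\notin\Omega_c$.
\end{enumerate}
Let $\calu_L$ (respectively $\calv_L$) consist of the direct sums of indecomposable objects all of whose degrees are $\leq0$ (respectively $\geq1$).
\end{definition}

These cases are exhaustive, since a polygon contains no arc and no lift of a closed geodesic. Note that $\Deg X[1]=\Deg X-1$. If $\wt X$ meets an infinite region, then its sign belongs to $\Deg X$.

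\begin{theorem}\label{thm:main}
The map $L\mapsto(\calu_L,\calv_L)$ is a bijection from the set of parametrised laminations of $\cals$ to the set of t-structures on $\cald^b(A)$.
\end{theorem}

The proof is divided into Propositions \ref{prop:tstructure}, \ref{prop:surjective} and \ref{prop:injective}.

\begin{example}
For the Kronecker algebra, $\cals$ is an annulus with one $\bullet$-point on each boundary component. Take the core curve $c$, and a leaf from each $\bullet$-point spiralling onto $c$ in either direction. A finite grading of $c$ extends uniquely, and both polygons are admissible by Remark \ref{rem:spiral}. The choices are an integer, a subset of $k^*$ and two directions, that is, an integer and a subset of $k^*\cup\{0,\infty\}$. This matches the known list of non-algebraic bounded t-structures on the projective line \cite{GKR04}.
\end{example}

\subsection{t-structures from laminations}

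Fix a parametrised lamination $L$. In this subsection a \emph{curve} is an arc, or a graded lift of a closed geodesic which is not a leaf. The endpoints of a curve are not endpoints of leaves.

Let $\bbp_r$ be a polygon. For $t\in\cali$ behind a side $\ell$, let $d(t)$ be the value of $\mu_\ell$ at the largest element of $E(\ell)$ below $t$. Thus $d(t)=d_i$ on $(z_{i-1},z_i)$ and $d(t+1)=d(t)-2$. On each component of $\R\setminus(r+\Z)$ the function $d$ is non-increasing, and it drops strictly at each vertex. If a curve $\arc xy$ meets $\bbp_r$, then
\begin{equation}\label{eq:inout}
\text{it enters with degree $d(x)-1$ and leaves with degree $d(y)$.}
\end{equation}
The first assertion is to be omitted if $x\in r+\Z$, and the second if $y\in r+\Z$. If neither occurs, we say that the curve \emph{passes through} $\bbp_r$.

\begin{lemma}\label{lem:pass}
Suppose that $\arc xy$ passes through $\bbp_r$, entering with degree $a$ and leaving with degree $b$. If $(x,y)$ meets $r+\Z$ then $a\leq b$, and otherwise $a\geq b$. Equality holds if and only if the two sides crossed are finite and meet in a corner of degree $0$.
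\end{lemma}
\begin{proof}
The points $x$ and $y$ lie behind different sides. In the first case $y$ and $x+1$ lie in one component of $\R\setminus(r+\Z)$, so $d(y)>d(x+1)=d(x)-2$. In the second case $d(x)>d(y)$. Now apply \eqref{eq:inout}. Equality means that the two values of $d$ just compared are finite and differ by one. Since the $d_i$ decrease strictly, this is the stated condition.
\end{proof}

\begin{lemma}\label{lem:hom}
We have $\Hom(\calu_L,\calv_L)=0$.
\end{lemma}
\begin{proof}
By \eqref{eq:tube} it suffices to show the following: if $X$ and $Y$ are elementary and $\Hom(X,Y)\neq0$, then some degree of $X$ is at least some degree of $Y$. This is clear if $Y\cong X$ or $Y\cong X[1]$. Otherwise there are distinct lifts $\wt X=\arc xy\preceq\wt Y=\arc{x'}{y'}$. They cross or have a common endpoint in $\Pi$.

If $\wt X$ is a leaf $\ell$, then $\wt Y\in\Bx(\ell,y)$. So $\mu_\ell(y)\in\Deg Y$, while the degree of $X$ is at least $\mu_\ell(y)$. If $\wt Y$ is a leaf $\ell$, then $\wt X\in\Bx(\ell,x')$. So $\mu_\ell(y')+1\in\Deg X$, while the degree of $Y$ is at most this number.

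In the remaining case the two curves cross a common leaf or meet a common region. For a common leaf $\ell$, let $z\in(x,y)$ and $z'\in(x',y')$ be the elements of $E(\ell)$ in these intervals. If $z'<z$, both would lie in $(x,y)$. Hence $z\leq z'$ and $\deg_\ell\wt X\geq\deg_\ell\wt Y$. For a common infinite region, its sign is a degree of both objects. Finally, let both curves meet $\bbp_r$. Since $x\leq x'<y\leq y'<x+1$, one of the intervals $[x,x']$ and $[y,y']$ misses $r+\Z$. So $d(x)-1\geq d(x')-1$ or $d(y)\geq d(y')$, and we conclude by \eqref{eq:inout}.
\end{proof}

\begin{proposition}\label{prop:tstructure}
The pair $(\calu_L,\calv_L)$ is a t-structure.
\end{proposition}
\begin{proof}
Clearly $\calu_L[1]\subseteq\calu_L$. Let $X$ be elementary and not in $\calu_L\cup\calv_L$, with lift $\wt X=\arc xy$. Call a point of $\wt X\cap\Lambda$ \emph{low} if the degree there is $\leq0$, and \emph{high} otherwise. Both kinds occur, and by continuity they form disjoint closed subsets of $\wt X$. The set $\wt X\cap\Lambda$ is compact for an arc and periodic for a band. So the crossings fall into maximal \emph{stretches} of one kind, finitely many for an arc and finitely many per period for a band. Consecutive stretches are separated by a passage through a polygon, because the degree does not change across an infinite region.

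Consider a low stretch, with $\wt X$ directed from $x$ to $y$. Let $\bbp_u$ and $\bbp_v$ be the polygons separating it from the previous and the next stretch. Put $u=x$ if it is the first stretch, and $v=y$ if it is the last. By Lemma \ref{lem:pass} we can choose representatives with
\[y-1<u\leq x<v\leq y,\qquad\text{that is,}\qquad \arc uv\preceq\wt X .\]
The leaves separating $u$ from $v$ are exactly those of the stretch. For each of them, $\arc uv$ and $\wt X$ lie in the same box. Hence $\arc uv\in\calu_L$. Likewise, if $\wt X$ is an arc, then $\arc x{u+1}$ and $\arc vy$ cross exactly the leaves before and after the stretch, with the same degrees as $\wt X$. In the same way each high stretch gives an arc $V\in\calv_L$ with $\wt X\preceq V$.

Thus every elementary object outside $\calu_L$ has a non-zero morphism to $\calv_L$, and every elementary object outside $\calv_L$ receives one from $\calu_L$. Together with Lemma \ref{lem:hom} and \eqref{eq:tube}, this gives $\calu_L={}^\perp\calv_L$ and $\calv_L=\calu_L^\perp$. In particular both subcategories are closed under extensions, so $\calu_L*(\calu_L*\calv_L)=\calu_L*\calv_L$.

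It remains to show that each indecomposable object lies in $\calu_L*\calv_L$. For an arc $X$ as above, the cone of $\arc uv\to X$ is $\arc x{u+1}\oplus\arc vy$, and its summands have fewer low stretches than $X$. So the claim holds for arcs by induction. For an elementary band object $X$ as above, the cone of $\arc uv\to X$ is a string object, so the claim holds again.

Finally, suppose that $B_m$ has a triangle $U\to B_m\to V\to$ with $U\in\calu_L$ and $V\in\calv_L$. If $B_m\in\calu_L$, then $B_{m+1}\in\calu_L$. Otherwise $U\to B_m$ is not a split epimorphism, so its composite with the Auslander--Reiten morphism $B_m\to B_m[1]$ vanishes. The nine lemma \cite[Proposition 1.1.11]{BBD82} then gives a triangle
\[U\oplus U\longrightarrow B_{m-1}\oplus B_{m+1}\longrightarrow V'\longrightarrow\]
in which $V'$ is an extension of $V$ by $V$. As $\calu_L*\calv_L$ is closed under summands, it contains $B_{m+1}$.
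\end{proof}

\section{The lamination of a t-structure}\label{sec:converse}

In this section $(\calu,\calv)$ is an arbitrary t-structure on $\cald$. Every statement proved for it also applies to its shifts $(\cald^{\leq n},\cald^{>n})$. We constantly use that no arcs $U\in\calu$ and $V\in\calv$ satisfy $U\preceq V$.

\subsection{Truncations as staircases}

\begin{lemma}\label{lem:noband}
If $X$ is indecomposable and $X\notin\calu\cup\calv$, then $U=\tau_{\leq0}X$ and $V=\tau_{\geq1}X$ are direct sums of string objects.
\end{lemma}
\begin{proof}
Suppose that a band object $B$ is a summand of $U$. Then $\Hom(V,B[1])$ is dual to $\Hom(B,V)=0$. If instead $B$ is a summand of $V$, then $\Hom(B,U[1])$ is dual to $\Hom(U,B)=0$. In both cases the corresponding component of the morphism $V\to U[1]$ vanishes. So $B$ is a summand of $X$, and $X\cong B$ lies in $\calu\cup\calv$, a contradiction.
\end{proof}

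A \emph{staircase} for an arc $X=\arc xy$ consists of points of $\Pi$
\[x=v_0<v_1<\dots<v_N\leq y,\qquad x\geq u_1>\dots>u_N>u_{N+1}=y-1\qquad(N\geq0)\]
such that
\[U_i=\arc{u_i}{v_i}\in\calu\quad(1\leq i\leq N),\qquad V_i=\arc{v_i}{u_{i+1}+1}\in\calv\quad(0\leq i\leq N).\]
Only $V_0$ and $V_N$ can be zero. The non-zero terms of $V_0,U_1,V_1,\dots,U_N,V_N$ are the \emph{pieces}. They form a path from $x$ to $y$, whose \emph{nodes} are $v_0,u_1,v_1,\dots,v_N,u_{N+1}$ modulo $1$, with repetitions omitted.

\begin{lemma}\label{lem:staircase}
Every arc has a staircase.
\end{lemma}
\begin{proof}
For an object $C$, let $h(C)$ be the number of indecomposable summands of $\tau_{\leq0}C\oplus\tau_{\geq1}C$. We use induction on $h(X)$. If $X\in\calu\cup\calv$, there is a staircase with the single piece $X$.

Otherwise let $W$ be an indecomposable summand of $U=\tau_{\leq0}X$. It is a string object by Lemma \ref{lem:noband}. The map $\Hom(W,U)\to\Hom(W,X)$ is bijective, and the morphisms $W\to U$ which are not split monomorphisms form a proper subspace. So some \emph{basis} morphism $W\to X$ lifts to a split monomorphism, say with complement $U'$. By the octahedral axiom its cone $C$ lies in a triangle $U'\to C\to\tau_{\geq1}X\to$, whence $h(C)=h(X)-1$. By Proposition \ref{prop:model} we may write
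\[W=\arc uv\preceq X,\qquad C=X'\oplus X'',\qquad X'=\arc x{u+1},\quad X''=\arc vy.\]
By induction each of $X'$ and $X''$ is zero or has a staircase.

Suppose that the first piece of $X''$ lies in $\calu$. It has the form $\arc v{v'}$ with $v'\leq y$, and the triangle $\arc uv\to\arc u{v'}\to\arc v{v'}\to$ shows that $\arc u{v'}\in\calu$. Replace $v$ by $v'$ and delete this piece. The remaining pieces form a staircase for the new $X''$, unless it is zero. Similarly, if the last piece of $X'$ lies in $\calu$, it has the form $\arc{u'}{u+1}$ with $u<u'\leq x$. The triangle $\arc uv\to\arc{u'}v\to\arc{u'}{u+1}\to$ allows us to replace $u$ by $u'$ and delete that piece.

We may therefore assume that the last piece $\arc s{u+1}$ of $X'$ and the first piece $\arc v{t+1}$ of $X''$ lie in $\calv$, when they exist. Their shifts $\arc us$ and $\arc tv$ by $[-1]$ also lie in $\calv$. Since $W\in\calu$ is not $\preceq$ either of them, we have $s<v$ and $t<u$. These are the inequalities needed for the pieces of $X'$, then $W$, then the pieces of $X''$ to form a staircase for $X$.
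\end{proof}

\subsection{Sectors and polygons}

Let $\arc xy$ be an arc and $n\in\Z$. Exactly one of the following holds:
\begin{itemize}
\item[(L$_n$)] there is an arc $\arc xv\in\cald^{\leq n}$ with $v\leq y$;
\item[(H$_n$)] there is an arc $\arc xv\in\cald^{>n}$ with $v\geq y$.
\end{itemize}
Indeed, the first piece of a staircase for $(\cald^{\leq n},\cald^{>n})$ gives one of them, and both together would give a non-zero morphism from $\cald^{\leq n}$ to $\cald^{>n}$. Define $\phi(x,y)\in\Zb$ by requiring that $\phi(x,y)\leq n$ if and only if (L$_n$) holds. Then $\phi(x,y)$ is non-increasing in $y$, and $\phi(x+1,y+1)=\phi(x,y)-2$. Moreover, $\arc xy\in\cald^{\leq n}$ implies $\phi(x,y)\leq n$, and $\arc xy\in\cald^{>n}$ implies $\phi(x,y)>n$.

The non-empty level sets of $\phi(p,-)$, taken modulo $1$, are the \emph{sectors} at $p$. We write $q\sim_pr$ if $q$ and $r$ lie in one sector at $p$.

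\begin{lemma}\label{lem:sector}
\begin{enumerate}[\rm(1)]
\item At an inner node of a staircase, no earlier node lies in the same sector as a later node. At an inner node $v_i$ we have more precisely
\[\phi(v_i,s)\geq1\ \text{ for } s\leq u_{i+1}+1,\qquad \phi(v_i,s)\leq-1\ \text{ for } s\geq u_i+1 .\]
\item For distinct points $p,q,r$ of $\Pi/\Z$, we have $r\sim_pq$ or $r\sim_qp$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The two inequalities follow from $V_i\in\calv$ and $U_i[1]=\arc{v_i}{u_i+1}\in\cald^{\leq-1}$. Later nodes have representatives in the first range, and earlier nodes in the second. At an inner node $u_i$, use $V_{i-1}[-1]=\arc{u_i}{v_{i-1}}\in\cald^{\geq2}$ and $U_i\in\calu$ in the same way.

(2) Exchanging $p$ and $q$ if necessary, we may assume that $p<r<q<p+1$. If the claim fails, there are integers $s,t$ with
\[\phi(p,r)>s\geq\phi(p,q),\qquad \phi(q,p+1)>t\geq\phi(q,r+1).\]
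So there are arcs $\arc pv\in\cald^{>s}$, $\arc pu\in\cald^{\leq s}$, $\arc q{v'}\in\cald^{>t}$ and $\arc q{u'}\in\cald^{\leq t}$ with
\[r\leq v<u\leq q,\qquad p+1\leq v'<u'\leq r+1.\]
Here the strict inequalities come from the vanishing of morphisms. It follows that
\[\arc pu\preceq\arc{v'-1}q=\arc q{v'}[-1]\in\cald^{\geq t+2},\qquad \arc q{u'}\preceq\arc{p+1}{v+1}=\arc pv[2]\in\cald^{\geq s-1}.\]
Hence $s\geq t+2$ and $t\geq s-1$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:vertex}
Suppose that $\phi(p,-)$ takes both a value $>n$ and a value $\leq n$. Then there is a unique $z\in(p,p+1)\cap(\cali\setminus\Pi)$ such that $\phi(p,y)>n$ for $y<z$ and $\phi(p,y)\leq n$ for $y>z$.
\end{lemma}
\begin{proof}
Uniqueness follows from \eqref{eq:dense}. Let $a=\sup\{y\mid\phi(p,y)>n\}$ and $b=\inf\{y\mid\phi(p,y)\leq n\}$. We must show that $[a,b]$ meets $\cali\setminus\Pi$. Suppose not. No complementary interval of $\cali$ has both endpoints in $\Pi$, so $a=b$. This point $q$ lies in $\Pi$ and is not isolated in $\cali$, so it is a puncture. Take $g$ and $w$ as in Proposition \ref{prop:model}(5), so that $p<gp<q<g^{-1}p+1<p+1$.

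If $\phi(p,q)>n$, then (H$_n$) forces $\arc pq\in\cald^{>n}$. Since $\phi(p,g^{-1}p+1)\leq n$, there is an arc $\arc pu\in\cald^{\leq n}$ with $q<u\leq g^{-1}p+1$. But then
\[\arc pu\preceq\arc q{g^{-1}p+1}\cong\arc pq[1-w]\in\cald^{>n},\]
a contradiction. If $\phi(p,q)\leq n$, then (L$_n$) forces $\arc pq\in\cald^{\leq n}$. There is an arc $\arc pv\in\cald^{>n}$ with $gp\leq v<q$. Now $\arc{q-1}{gp}\cong\arc pq[w-1]$ lies in $\cald^{\leq n}$, and $\arc{q-1}{gp}\preceq\arc pv$. This is again a contradiction.
\end{proof}

The \emph{vertices} of $p$ are the points $z$ of Lemma \ref{lem:vertex}, for all $n$, together with the two adjacent $\bullet$-points if $p$ is on the boundary. For a puncture $p$ we have $\phi(p,gy)=\phi(p,y)-w$. So there are two possibilities. Either $\phi(p,-)$ is constant and infinite, and we call $p$ an \emph{infinite puncture}. Or it is finite everywhere, and the vertices form a $g$-invariant sequence indexed by $\Z$.

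\begin{lemma}\label{lem:polygons}
A boundary point has finitely many vertices. For $p$ not an infinite puncture, let $\bbp_p$ be the convex hull of $p$ and its vertices, with the sides joining consecutive vertices removed. The sets $\bbp_p$ are pairwise disjoint and open in $\wt\cals$.
\end{lemma}
\begin{proof}
Let $z<z'$ be vertices of $p$, and let $q\in\Pi\cap(z,z')$. Any $r\neq p$ in $\Pi/\Z$ outside $(z,z')$ satisfies $r\not\sim_pq$. So $r\sim_qp$ by Lemma \ref{lem:sector}(2). Thus all points of $\Pi$ outside $(z,z')$ lie in one sector at $q$. By \eqref{eq:dense},
\begin{equation}\label{eq:nested}
\text{all vertices of $q$ lie in $[z,z']$ modulo $1$.}
\end{equation}
Let $p$ be on the boundary. Let $P$ be the ideal polygon spanned by $p$ and $M$ of its vertices, including the two adjacent $\bullet$-points. For $1\neq g\in G$ the point $gp\neq p$ lies behind a side of $P$, and by \eqref{eq:nested} so does $gP$. Hence the interior of $P$ embeds in $\cals$. Its area is $(M-1)\pi$, so $M$ is bounded. Finally, \eqref{eq:nested} shows that $\bbp_q$ lies behind a side of $\bbp_p$ whenever $q\neq p$.
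\end{proof}

\subsection{Grading the leaves}

Call a geodesic $\ell$ with endpoints in $\cali\setminus\Pi$ \emph{free} if it is disjoint from every $\bbp_p$. The sides of the polygons are free. If $\ell$ is free and $p\in\Pi$, then
\begin{equation}\label{eq:free}
\text{all points of $\Pi$ separated from $p$ by $\ell$ lie in one sector at $p$.}
\end{equation}

\begin{lemma}\label{lem:box}
Let $\ell$ be free and $z\in E(\ell)$.
\begin{enumerate}[\rm(1)]
\item If $X\in\Bx(\ell,z)$ is an arc, then exactly one piece of a staircase for $X$ crosses $\ell$, and this piece lies in $\Bx(\ell,z)$.
\item The box $\Bx(\ell,z)$ contains an arc of $\calu$ or an arc of $\calv$, but not both.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $X=\arc xy$. If the path crossed $\ell$ more than once, some node would be separated by $\ell$ from both an earlier and a later node. This contradicts \eqref{eq:free} and Lemma \ref{lem:sector}(1). So there is one crossing piece, and it runs from the side of $x$ to the side of $y$. By the inequalities defining a staircase, it is
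\begin{equation}\label{eq:piece}
\begin{aligned}
&U_i\quad\text{with}\quad z^-<u_i\leq x,\quad z<v_i\leq y,\qquad\text{or}\\
&V_i\quad\text{with}\quad x\leq v_i<z,\quad y\leq u_{i+1}+1<z^+ .
\end{aligned}
\end{equation}

(2) The box contains an arc by \eqref{eq:dense}, so it contains an arc of $\calu$ or $\calv$ by (1). Suppose that it contains both $U=\arc xy\in\calu$ and $V=\arc{x'}{y'}\in\calv$. Apply (1) to $\arc x{y'}$.

Assume first that the crossing piece is $U_i$. By \eqref{eq:free} we have $\phi(v_i,x'+1)=\phi(v_i,u_i+1)\leq-1$. So there is an arc $\arc{v_i}{t+1}\in\cald^{\leq-1}$ with $t\leq x'$, which means that $\arc t{v_i}\in\calu$. We claim that $y'<t+1$. This is clear if $v_i=y'$. Otherwise it follows from $\phi(v_i,y')\geq1>\phi(v_i,t+1)$. Hence $\arc t{v_i}\preceq V$, a contradiction.

Assume next that the crossing piece is $V_i$. Then $\phi(v_i,y)=\phi(v_i,u_{i+1}+1)\geq1$, so there is an arc $\arc{v_i}t\in\calv$ with $t\geq y$. We have $t<x+1$. This is clear if $v_i=x$, and otherwise it follows from $\phi(v_i,x+1)\leq-1<\phi(v_i,t)$. Hence $U\preceq\arc{v_i}t$, a contradiction.
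\end{proof}

For a free geodesic $\ell$, define $\mu_\ell(z)\in\Zb$ by
\[\mu_\ell(z)\leq n\iff\Bx(\ell,z)\text{ contains an arc of }\cald^{\leq n}.\]
By Lemma \ref{lem:box}(2), $\mu_\ell(z)>n$ if and only if the box contains an arc of $\cald^{>n}$. This defines a $G$-invariant family of extended gradings. It is continuous, because containing a given arc is an open condition on $(\ell,z)$.

\begin{corollary}\label{cor:free}
\begin{enumerate}[\rm(1)]
\item Let $X$ be an elementary object with a lift $\wt X$ crossing a free geodesic $\ell$. If $X\in\calu$ then $\deg_\ell\wt X\leq0$, and if $X\in\calv$ then $\deg_\ell\wt X\geq1$.
\item If $y\in\Pi\cap(z_{i-1},z_i)$ lies behind the side $\ell_i$ of $\bbp_p$, then $\mu_{\ell_i}(z_{i-1})=\phi(p,y)$.
\item If the three sides of an ideal triangle are free, they have the same infinite grading.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) For arcs this is the definition. Let $X$ be a band object with $\wt X=\arc\xi\zeta\in\Bx(\ell,z)$, and suppose that $\mu_\ell(z)\geq1$. By \eqref{eq:dense} there is an arc $\arc xy$ with $\xi<x<z$ and $\zeta<y<z^+$. Its crossing piece lies in $\calv$, so it is some $V_i$. By \eqref{eq:piece} we have $\wt X\preceq V_i$, and so $X\notin\calu$. If $\mu_\ell(z)\leq0$, choose instead $z^-<x<\xi$ and $z<y<\zeta$. The crossing piece is then some $U_i\preceq\wt X$, and so $X\notin\calv$.

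(2) Let $t$ be the second node of a staircase for $\arc py$. If $t\neq y$ then $p\not\sim_ty$, so $t\sim_py$ by Lemma \ref{lem:sector}. Hence the first piece is the one crossing $\ell_i$. It lies in $\calu$ if and only if $\phi(p,y)\leq0$. Now apply this to all shifts of the t-structure.

(3) Let the triangle have vertices $z_1<z_2<z_3<z_1+1$ and sides $a=z_1z_2$, $b=z_2z_3$, $c=z_3z_1$. Take an arc $\arc xy$ with $z_1<x<z_2<y<z_3$. By \eqref{eq:free} and Lemma \ref{lem:sector}(1), no node of its staircase lies behind $c$. So a single piece crosses both $a$ and $b$, and it lies in $\Bx(a,z_2)\cap\Bx(b,z_2)$. Applying this to all shifts gives $\mu_a(z_2)=\mu_b(z_2)$. The same holds at the other two vertices. Therefore
\[\mu_a(z_2)=\mu_b(z_2)=\mu_c(z_3)+1=\mu_a(z_1+1)+2=\mu_a(z_2)+1,\]
so all these values are equal and infinite.
\end{proof}

\subsection{Proof of the classification}

\begin{proposition}\label{prop:surjective}
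There is a parametrised lamination $L$ with $(\calu,\calv)=(\calu_L,\calv_L)$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the closure of the set of sides of the polygons $\bbp_p$. Its members are pairwise disjoint and miss all polygons. None of them ends in $\Pi$: boundary points are isolated in $\cali$, and the sides project to simple geodesics, which avoid fixed neighbourhoods of the cusps. So $\Lambda$ is a lamination with free leaves. We give it the continuous grading $\mu$ defined above. Each $\bbp_p$ is a region, and it is admissible by Corollary \ref{cor:free}(2).

Let $R$ be any other region. It does not meet $\partial\wt\cals$, since the polygons cover the boundary. Its closure is the convex hull of a nowhere dense subset of the circle, so it has at least three sides. Every geodesic joining two endpoints of sides of $R$ lies in the closure of $R$, and is therefore free. Any two such geodesics are linked by a chain of triangles with sides of this kind. By Corollary \ref{cor:free}(3) they all have the same infinite grading. Thus $R$ is an infinite region and $(\Lambda,\mu)$ is a graded lamination. Note also that a curve contained in $R$ crosses one of these free geodesics, since $R$ has sides on both sides of the curve.

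For a finite closed leaf $\ell$ over $c$, take the grading $\arc{z^-}z$ with $\mu_\ell(z)=0$. Let $\Omega_c$ be the set of $\lambda$ for which the elementary band object with this grading and parameter $\lambda$ lies in $\calu$. This defines $L$.

We claim that an elementary object $X$ of $\calu$ lies in $\calu_L$, and that one of $\calv$ lies in $\calv_L$. If its lift is not a leaf, each element of $\Deg X$ is the degree at a free geodesic, and Corollary \ref{cor:free}(1) applies. Suppose that the lift is a leaf $\ell$, graded as $\wt X=\arc{z^-}z$. Then $\wt X\preceq V$ for all $V\in\Bx(\ell,z)$, and $U\preceq\wt X$ for all $U\in\Bx(\ell,z^-)$. So $X\in\calu$ implies $\mu_\ell(z)\leq0$, and $X\in\calv$ implies $\mu_\ell(z)=\mu_\ell(z^-)-1\geq0$. If $\mu_\ell(z)\neq0$, the claim follows at once from Definition \ref{def:deg}. If $\mu_\ell(z)=0$, it follows from the choice of $\Omega_c$.

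Now let $X$ be any elementary object. By the claim and Lemma \ref{lem:noband}, we have $\tau_{\leq0}X\in\calu_L$ and $\tau_{\geq1}X\in\calv_L$. So the two t-structures have the same truncations on $X$. By \eqref{eq:tube} their halves contain the same indecomposable objects, and they are equal.
\end{proof}

\begin{proposition}\label{prop:injective}
A parametrised lamination $L$ is determined by $(\calu_L,\calv_L)$.
\end{proposition}
\begin{proof}
Let $\phi$ be the function attached to $(\calu_L,\calv_L)$. Let $\bbp_p$ be a polygon of $L$, and let $y\in\Pi\cap(z_{i-1},z_i)$. If (L$_n$) holds for $\arc py$, an arc of $\cald^{\leq n}$ leaves $\bbp_p$ through a side $\ell_j$ with $j\leq i$. So $d_i\leq d_j\leq n$. In the same way (H$_n$) implies $d_i>n$. Hence $\phi(p,y)=d_i$. If instead $p$ is a puncture in an infinite region, every arc ending at $p$ has the sign of that region among its degrees. So $\phi(p,-)$ is constant and infinite.

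By \eqref{eq:dense}, $\phi$ therefore determines the polygons and the gradings of their sides. Density and continuity then determine $\Lambda$ and $\mu$. Finally, $\Omega$ is recovered from Definition \ref{def:deg}(3).
\end{proof}

\emph{Proof of Theorem \ref{thm:main}.} Combine Propositions \ref{prop:tstructure}, \ref{prop:surjective} and \ref{prop:injective}. \qed

\begin{remark}
The proof uses nothing about $\cald$ beyond Proposition \ref{prop:model} and the fact that it is Hom-finite and Krull--Schmidt. The current version of \cite{OPS18} establishes the surface model for graded gentle algebras. So Theorem \ref{thm:main} also holds, with the same proof, for the perfect derived category of a homologically smooth and proper graded gentle algebra. These are the partially wrapped Fukaya categories of graded surfaces with a stop on each boundary component \cite{HKK17,LP20}.
\end{remark}

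\section{A geometric model for the hearts of a gentle algebra}\label{sec:heart}

The following definition extends the zigzag curves of a graded simple coordinate in \cite{C23}.

\begin{definition}
An ungraded arc or a primitive closed geodesic is a \emph{zigzag curve} of a graded lamination if its lift crosses a finite leaf and, whenever the lift passes through a polygon, it crosses two sides which meet in a corner of degree $0$.
\end{definition}

\begin{theorem}\label{thm:heart}
Let $L=(\Lambda,\mu,\Omega)$ be a parametrised lamination, and let $\calh$ be the heart of $(\calu_L,\calv_L)$.
\begin{enumerate}[\rm(1)]
\item An indecomposable object has a shift in $\calh$ if and only if it is supported on a zigzag curve or on a finite closed leaf. This shift is unique and is determined by $\Deg X=\{0\}$. Every closed zigzag curve is gradable.
\item The t-structure is bounded if and only if all leaves are finite. It is stable under shift if and only if all leaves are infinite.
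\item A bounded heart $\calh$ is algebraic if and only if $\Lambda$ consists of finitely many $\bullet$-arcs modulo $G$, that is, if and only if $\Lambda$ is a simple coordinate.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) An indecomposable object $X$ lies in $\calh$ if and only if $\Deg X=\{0\}$. For closed leaves the assertion is Definition \ref{def:deg}. If any other curve has a single finite degree, it is zigzag by Lemma \ref{lem:pass}. Conversely, suppose that a graded lift takes both degrees $\leq n$ and degrees $>n$. As in the proof of Proposition \ref{prop:tstructure}, a change between the two occurs at a passage through a polygon. By Lemma \ref{lem:pass} this is impossible for a zigzag curve. So its degree is constant and finite. If the curve is closed, the deck transformation along it acts on a graded lift as a shift and preserves this degree. Hence the shift is zero and the curve is gradable.

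(2) If all leaves are finite, there are no infinite regions. Each $\Deg X$ is then a compact subset of $\Z$, so the t-structure is bounded. If a leaf is infinite, an arc crossing it has an infinite degree, so the t-structure is unbounded. Shifting the t-structure adds a constant to $\mu$. So the second assertion follows from Theorem \ref{thm:main}.

(3) Suppose that an arc $X=\arc xy$ passes through $\bbp_r$. Choose $r\in(x,x+1)$. Proposition \ref{prop:model}(3) gives a triangle
\[\arc xr\to X\to\arc ry\to\quad\text{if } r<y,\qquad \arc{r-1}y\to X\to\arc xr\to\quad\text{if } r>y .\]
The outer terms cross the leaves before and after $\bbp_r$, with the same degrees as $X$. We call this \emph{cutting} $X$. An arc which crosses $\Lambda$ at least twice can be cut, because $\Lambda$ is nowhere dense and all regions are polygons.

Assume that $\calh$ is a length category, and that some arc crosses $\Lambda$ infinitely often. Its degree changes only finitely many times. Cutting at these places, we find an arc which crosses $\Lambda$ infinitely often and, after a shift, lies in $\calh$. Each further cut gives a short exact sequence in $\calh$ with non-zero outer terms, one of which again crosses $\Lambda$ infinitely often. This contradicts finite length. So every arc crosses $\Lambda$ finitely often.

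Now consider the arcs of the simple $A$-modules. They cut $\cals$ into polygons with one $\bullet$-point each \cite[Section 2]{C23}. Every leaf crosses one of these arcs, and there are only finitely many crossings on $\cals$. So there are finitely many leaves modulo $G$. Each end of a leaf eventually stays in one of these polygons, and hence ends at a $\bullet$-point.

Conversely, let $\Lambda$ be a simple coordinate. For each $G$-orbit of leaves, take the arc $S_i$ joining the $\circ$-points of the two polygons adjacent to a leaf, graded so that it lies in $\calh$. Lifts of these arcs meet only at endpoints. At $p$, the oriented intersections between them have degrees $d_i-d_j\geq1$ with $i<j$. Repeated cutting shows that the $S_i$ generate every string object, and hence $\cald$. So they form a simple-minded collection. Its algebraic heart is contained in $\calh$, and therefore equals $\calh$.
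\end{proof}

\begin{remark}
In the algebraic case there are no closed leaves and no parameters, and part (1) is Chang's description of the indecomposable objects. In every case, the morphisms between elementary objects of $\calh$, and the extensions $\operatorname{Ext}^1_\calh(X,Y)=\Hom(X,Y[1])$, are read from their intersections by Proposition \ref{prop:model}(2).
\end{remark}

\section{An example}\label{sec:example}

Recall that the HRS-tilt of a heart $\calh_0$ at a torsion pair $(\mathcal T,\mathcal F)$ is the heart $\mathcal F[1]*\mathcal T$ \cite{HRS96}. Let $A$ be given by the quiver
\[\xymatrix@C=1.4cm{1\ar@<.6ex>[r]^{a_1}\ar@<-.6ex>[r]_{b_1}&2\ar@<.6ex>[r]^{a_2}\ar@<-.6ex>[r]_{b_2}&3\ar[r]^{a_3}&4\ar@/^2.2pc/[lll]^{a_4}}\]
with relations $a_1a_2$, $a_2a_3$, $a_3a_4$, $a_4a_1$ and $b_1b_2$, where paths are composed from left to right. It is gentle, with maximal paths $a_1b_2a_3$ and $a_4b_1a_2$.

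\begin{theorem}\label{thm:example}
The category $\cald^b(A)$ has a bounded heart which is neither an HRS-tilt of an algebraic heart nor the heart of a stability condition.
\end{theorem}
\begin{proof}
(1) \emph{The surface.} The surface $\cals$ is a torus with one puncture and one boundary component, which carries two marked points of each colour. The closed curve $c$ parallel to the boundary corresponds to the homotopy band $(a_1b_2a_3)(a_4b_1a_2)\,b_2^{-1}b_1^{-1}$. So $c$ has winding number $0$, and its elementary band objects are the shifts of complexes
\[P_3\longrightarrow P_2\oplus P_4\longrightarrow P_1 .\]
The projective modules $P_1,\dots,P_4$ have dimension vectors $(1,2,2,1)$, $(0,1,2,1)$, $(0,0,1,1)$ and $(1,1,1,1)$. Hence these band objects have class $0$ in $K_0(\cald^b(A))$.

The arcs of $\cals$ dual to the projective modules cut it into two polygons, one for each maximal path. Each maximal path visits each vertex once, so every such arc lies between the two different polygons. A closed curve therefore has an even number of homotopy letters. Its winding number is, up to sign, the number of direct letters minus the number of inverse ones. So all winding numbers of $\eta$ are even.

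(2) \emph{The lamination.} Choose a non-separating simple closed curve $\gamma$ disjoint from $c$, and orient $c$ and $\gamma$. Let $\Lambda$ consist of $c$, $\gamma$ and four further disjoint leaves. Two of them start at the $\bullet$-points and spiral onto $c$ from outside, in the same direction. The other two spiral onto $c$ from inside, in the same direction, and their other ends spiral onto the two sides of $\gamma$. Orient these four leaves so that they follow the orientation of $c$. Choose the directions of spiralling at $\gamma$ so that they also follow the orientation of $\gamma$.

There are three regions: two polygons with one corner around the boundary $\circ$-points, and a polygon with four corners around the puncture. The unit tangent field of $\Lambda$ is continuous, so it extends to a neighbourhood of $\Lambda$. Each region contains the puncture or part of the boundary, so it extends further to a nowhere vanishing vector field on the punctured surface. Let $\eta'$ be the resulting line field. Its winding numbers are even, and that of $c$ is $0$. By the Poincar\'e--Hopf formula, $\eta$ and $\eta'$ also have the same winding number around the puncture.

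By \cite[Theorem 1.2.4]{LP20}, line fields on a surface of genus one are classified, up to homotopy and diffeomorphisms fixing the boundary, by their boundary winding numbers $w(\partial_j)$ and by
\[\gcd\bigl(w(\alpha),w(\beta),w(\partial_1)+2,\dots,w(\partial_b)+2\bigr).\]
Here $\alpha$ and $\beta$ are simple closed curves meeting once, and the puncture counts as a boundary component. This invariant equals $2$ for both $\eta$ and $\eta'$. After moving $\Lambda$ by a diffeomorphism, which preserves $c$ up to isotopy, we may assume that $\eta'$ is homotopic to $\eta$.

The leaves are tangent to $\eta'$, so they carry a continuous finite grading. All corners have degree $0$ by Remark \ref{rem:spiral}. Choose any parameters $\Omega$. By Theorems \ref{thm:main} and \ref{thm:heart} we obtain a bounded heart $\calh$ which contains an elementary band object $B$ on $c$. Since $B\neq0$ has class zero, $\calh$ is not the heart of a stability condition.

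(3) \emph{The heart is not a tilt.} Suppose that $\calh=\mathcal F[1]*\mathcal T$ for a torsion pair in an algebraic heart $\calh_0$. Take a triangle $F[1]\to B\to T\to$ with $F\in\mathcal F$ and $T\in\mathcal T$. Non-zero objects of $\calh_0$ have non-zero classes, so $F$ and $T$ are both non-zero. This is a truncation triangle for $\calh_0$. By Lemma \ref{lem:noband}, $F[1]$ and $T$ are sums of string objects, and these lie in $\calh$. Both morphisms $F[1]\to B\to T$ are non-zero, since $B$ is indecomposable.

So there are arcs $U,V\in\calh$ with $U\preceq\wt B\preceq V$, where $\wt B=\arc{z^-}z$ lies on a leaf $\ell$. Then $U\in\Bx(\ell,z^-)$ and $V\in\Bx(\ell,z)$. Hence $\mu_\ell(z^-)=0=\mu_\ell(z)$, which contradicts $\mu_\ell(z)=\mu_\ell(z^-)-1$.
\end{proof}

\begin{remark}
The algebra above has infinite global dimension. We do not know whether every bounded heart over an ungraded gentle algebra of finite global dimension is an HRS-tilt of an algebraic heart. Theorems \ref{thm:main} and \ref{thm:heart} hold regardless of the answer.
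\end{remark}

\end{document}
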